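\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}\newcommand{\bT}{\mathbb T}
\newcommand{\cM}{\mathcal M}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cH}{\mathcal H}
\newcommand{\fh}{\mathfrak h}\newcommand{\sg}{\mathsf g}
\newcommand{\err}{O(e^{-\epsilon t})}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sk}{Sk}\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\wt}{wt}

\begin{document}
\title{From $\C^\times$-orbits to dual boundary complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

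\begin{abstract}
We prove the geometric $P=W$ conjecture of Katzarkov, Noll, Pandit and Simpson in every rank $n\ge3$ for three families of moduli spaces: the $SL_n$ and $GL_n$ character varieties of compact curves of genus at least $2$, in degree zero or coprime degree; the character varieties of punctured curves with generic regular monodromies; and a family of wild character varieties over $\mathbb{CP}^1$. We follow the $\C^\times$-action out to infinity, combining it in the wild case with a dilation of the curve, and find that a cone of Hitchin fibers converges to a single corner of the compactified character variety. We also show that each of these varieties has a log Calabi--Yau compactification whose dual complex is homeomorphic to a sphere.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Two ways of going to infinity}
Recall that nonabelian Hodge theory puts two algebraic structures on a single topological space $\cM$. As a moduli space of Higgs bundles, $\cM$ has a proper Hitchin map $h:\cM\to\cB\simeq\C^d$. A point far out in $\cM$ thus determines a direction in $\cB$, and we get a map $\bar h$ from the complement of a compact set to a sphere $\bS$ of dimension $2d-1$.

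As a character variety, $\cM$ is affine of dimension $2d$. Compactify it by a divisor $D$, and let $\cD$ be the dual complex of $D$. Recording which components of $D$ are close to a given point gives a second map, $\ev$, from the complement of a compact set to $\cD$.

The \emph{geometric $P=W$ conjecture} \cite{KNPS,Si3} says that these two maps agree: there should be a homotopy equivalence $\sigma:\bS\to\cD$ with
\begin{equation}\label{eq:conj}
\sigma\circ\bar h\simeq\ev .
\end{equation}
Theorem \ref{thm:main} below proves this for the three families listed in \S\ref{sec:families}.

\subsection{Earlier work}
The cohomological $P=W$ conjecture \cite{dCHM} was proven for $GL_n$ in \cite{MS,HMMS}. The geometric conjecture has been established for the Painlev\'e spaces \cite{NS}, in rank one and for compact curves of genus one \cite{MMS}, and very recently for rank two character varieties \cite{HS}.

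In arbitrary rank, Su \cite{Su1,Su2} showed that $\cD$ is a homotopy sphere for very generic character varieties of punctured curves and for certain wild ones, building on Mellit's cell decomposition \cite{Me}. As far as we know, \eqref{eq:conj} was open for these spaces in general rank, and for compact curves so was the homotopy type of $\cD$. Log Calabi--Yau compactifications are also studied in \cite{Su3}; we claim no novelty for their existence alone.

\subsection{The $\C^\times$-action}
To compare the two maps we need a controlled way of going to infinity. Without irregular singularities we can rescale the Higgs field. In the wild case this changes the singularity type. Fredrickson and Neitzke \cite{FN} observed that over $\mathbb{CP}^1$ the change can be undone by an automorphism of the curve, and they studied the fixed points of the resulting $\C^\times$-action.

We use the other end of its orbits. The action lets us keep the spectral curve, with all of its homology, at a fixed size while the Higgs field becomes large. The eigenlines then decouple, and their holonomies give coordinates
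\[
\zeta=x+i\theta: h^{-1}(\cC)\longrightarrow\cC\times\bT
\]
over a cone $\cC\subset\cB$. These are holomorphic on the character variety up to an exponentially small error. Such coordinates were predicted in \cite{GMN}, and for compact curves sharp estimates on the metric are known \cite{Fr,Mo2}. We need less, and give a direct proof which requires no analysis near the branch points.

\subsection{Corners}
The main step is to locate $h^{-1}(\cC)$ in the compactification. We do this without computing any Stokes data. A Fubini--Study potential, averaged over Hitchin fibers, is an almost convex function on $\cC$ of linear growth. (Such averages are familiar from Ronkin functions, and from Li's work on the SYZ conjecture \cite{Li}.) In almost every direction its gradient has a limit, and this forces the Hitchin fibers to shrink to a point of $D$. The holomorphic volume form has a nonzero period on them, so that point must be a \emph{corner}, where $2d$ components of $D$ meet. This reduces \eqref{eq:conj} to a question about $\cD$ alone.

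\subsection{The skeleton}
We answer that question using the essential skeleton of Kontsevich and Soibelman \cite{KS}, as was done in genus one in \cite{MMS}. For a compact curve, cutting along one loop exhibits the skeleton as the product of a vector space with $\C^{n-1}/S_n\simeq\C^{n-1}$. In \S\ref{sec:example} we spell this out for $SL_3$ in genus $2$.

We do not treat non-regular conjugacy classes at punctures, nor ramified irregular types such as those of \cite{FN}.

\section{The spaces $\cM$}

\subsection{Three families}\label{sec:families}
Fix $n\ge3$, a compact curve $C$ of genus $g$, and a finite set $P\subset C$. We consider the following character varieties.
\begin{itemize}
\item[(A)] $g\ge2$, $P=\emptyset$, $G=GL_n$ or $SL_n$, and $\omega$ is either $1$ or a primitive $n$-th root of unity. Then
$\cM=\{(A_i,B_i)\in G^{2g}:\prod[A_i,B_i]=\omega\}/\!/G$.
\item[(B)] $P\neq\emptyset$ and $2g-2+|P|>0$. Then $\cM$ parameterizes rank $n$ local systems on $C-P$ with $n$ prescribed distinct eigenvalues at each puncture. These are \emph{generic}: the product of all of them is $1$, but for $0<j<n$ no product of $j$ eigenvalues from each puncture is $1$.
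\item[(C)] $C=\mathbb{CP}^1$ and $P=\{\infty\}$. Fix $m\ge1$ and distinct $c_1,\dots,c_n\in\C$. Then $\cM$ parameterizes connections with exponential factors $q_a=\frac{2c_a}{m+1}z^{m+1}$ and fixed generic formal monodromy. In terms of Stokes matrices,
\[
\cM=\{(S_1,\dots,S_{2m+2})\in(U_-\times U_+)^{m+1}: S_1\cdots S_{2m+2}=\tau\}/H .
\]
Here $\tau$ is diagonal and generic, $U_\pm$ are the unipotent triangular groups, and the diagonal torus $H\subset PGL_n$ acts freely by conjugation.
\end{itemize}
In (B) and (C) the local systems carry trivial weights. Unless we say otherwise, ``holomorphic'' and ``regular'' refer to the character variety.

\subsection{Standard facts}
We use the following from \cite{Hi,Si1,Si2,BB,Yo,BNR}.
\begin{itemize}
\item[(F1)] $\cM$ is affine, of pure dimension $2d$. It is smooth except in (A) with $\omega=1$, where it is irreducible, locally factorial and terminal \cite{BS}. Its smooth locus $\cM^s$ has an algebraic symplectic form $\varpi$. Put $\Omega=\varpi^d$.
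\item[(F2)] $\cM$ is homeomorphic to a moduli space of (parabolic) Higgs bundles $(E,\varphi)$. The characteristic polynomial gives a proper map $h$ to an affine space $\cB$ of dimension $d$. The fiber over a smooth connected spectral curve lies in $\cM^s$. It is a torsor for the Jacobian, or for the Prym variety if $G=SL_n$.
\item[(F3)] A point of $\cM^s$ is a hermitian bundle $E$ on $C-P$ with a (projectively) flat connection $\nabla=\nabla^u+\psi$. Here $\nabla^u$ is unitary, $\psi=\varphi+\varphi^\dagger$, and $(\nabla^u)^*\psi=0$. The tangent space consists of the variations $a=\dot\nabla$ lying in
\[
\cH=\{a\in L^2\Omega^1(C-P,\End E):\nabla a=\nabla^*a=0\},
\]
traceless if $G=SL_n$. The complex structure $J$ is multiplication by $i$, and $\varpi(a,b)=\int\Tr a\wedge b$. The $L^2$ metric $\sg$ is hyperk\"ahler, hence Ricci-flat.
\end{itemize}

In the smooth cases $\cM$ is also irreducible. Indeed, an affine variety has no homology above degree $2d$, so the fibers of $h$ have complex dimension at most $d$. Thus every component maps onto $\cB$, and we will see in a moment that some fiber is connected.

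\subsection{The Hitchin base and the $\C^\times$-action}\label{sec:action}
Write $\cB=b^0+\cB_0$, with $\cB_0$ a vector space. In (A) and (B),
\[
\cB_0=\bigoplus_{i=1}^n H^0\bigl(C,K_C^i((i-1)P)\bigr),
\]
omitting $i=1$ for $SL_n$. Let $t>0$ act on the $i$-th summand by $t^i$, and let $\rho_t$ be the identity map of $C$.

In (C), $\cB_0$ is spanned by the monomials $z^iy^j$ with $i+mj\le mn-m-2$. We take $b^0$ to be $\prod(y-c_az^m)$ plus the terms with $i+mj=mn-m-1$ that fix the residues. Following \cite{FN}, put
\[
\rho_t(z)=t^{1/(m+1)}z,
\]
and let $t$ act on $z^iy^j$ by $t^{(mn-i-mj)/(m+1)}$.

In all cases we set $\bS=(\cB_0-0)/\R_+$, and let $\bar h$ be induced by $h-b^0$. If $\varphi$ lies over $b^0+t\cdot\beta$, then as $t\to\infty$ the spectral curve of $t^{-1}\rho_t^*\varphi$ converges, holomorphically in $\beta$, to a curve $\Sigma_\beta$. This curve is $y^n+\beta=0$ in (A) and (B), and $\prod(y-c_az^m)+\beta=0$ in (C), where we complete it by its $n$ points at infinity.

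There is a $\beta_0$ for which $\Sigma=\Sigma_{\beta_0}$ is smooth and connected. In (C) take a nonzero constant. In (A) and (B) take a general section of $K_C^n((n-1)P)$, which is globally generated since $n\ge3$. In (A) this cover is totally ramified, so the Prym variety is connected too.

\subsection{Compactifications}\label{sec:cpt}
By a \emph{compactification} we mean a projective dlt pair $(X,D)$, with $D=\sum D_i$ reduced and $X-D=\cM$. If $\cM$ is smooth this includes the simple normal crossing (snc) ones. The dual complex $\cD$ has a simplex for each stratum of $D$. Its homotopy type is independent of the compactification, by \cite[Theorem 28]{dFKX} applied to a common resolution.

A \emph{corner} is a zero-dimensional stratum $p$. Near $p$ the pair is snc, so $D=\{w_1\cdots w_{2d}=0\}$ in local coordinates. Let $\sigma_p$ be the corresponding top simplex, and $T_p$ a small torus $\{|w_j|=\delta\}$.

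Choose regular neighborhoods $U_i\supset D_i$, so that the components of their intersections correspond to the strata. A partition of unity subordinate to the $U_i-D$ defines the map $\ev$ to $\cD$, and any two choices are linearly homotopic. Given a corner $p$, we will use $\phi_i/\sum\phi_j$, where $\phi_i\ge0$ is continuous on $X-D_i$, supported in $U_i$, tends to $\infty$ along $D_i$, and equals $-\log|w_i|$ near $p$ if $p\in D_i$.

\section{Coordinates along the orbits}

\subsection{Periods}
Let $S\subset C$ be the complement of small discs around $P$ and the branch points of $\Sigma$. Its preimage $\tilde S\subset\Sigma$ is connected. Choose cycles $\gamma_1,\dots,\gamma_{2d}$ in $\tilde S$ giving a basis of $H_1(\Sigma)$, or of the kernel of $H_1(\Sigma)\to H_1(C)$ for $SL_n$. The intersection matrix $(\gamma_j\cdot\gamma_k)$ is nondegenerate.

For $\beta$ near $\beta_0$ and $t$ large, we pull back everything over $b^0+t\cdot\beta$ by $\rho_t$. This does not change the $L^2$ norm of $1$-forms. The spectral cover of $S$ is then identified with $\tilde S$, and carries the eigenvalue $1$-form $\lambda$, of size $t$. Put
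\[
x_j=2\re\oint_{\gamma_j}\lambda .
\]
Let $x^\infty(\beta)$ be the corresponding periods of $\Sigma_\beta$, so that $x^\infty(t\cdot\beta)=t\,x^\infty(\beta)$. Varying $\lambda$ identifies $\cB_0$ with the holomorphic (Prym) differentials on $\Sigma$, so $x^\infty$ is a local diffeomorphism. Normalize $|x^\infty(\beta_0)|=1$.

By \S\ref{sec:action}, $x=x^\infty+o(t)$, and the derivative of $x$ with respect to $x^\infty$ tends to the identity. Hence $x$ identifies an open subset of $\cB$ with a \emph{truncated cone} $\cC\subset\R^{2d}$, by which we mean the unbounded part of an open round cone cut off by a hyperplane. From now on $t=|x|$. We shrink $\cC$ freely. All estimates are uniform on $h^{-1}(\cC)$, and $\epsilon>0$ may decrease from line to line.

\subsection{Decoupling}
The analytic input is the following estimate of Mochizuki \cite[\S2]{Mo1}.

\begin{thm}\label{thm:moch}
Let $\varphi=f\,dz$ be the Higgs field of a rank $n$ harmonic bundle on the unit disc. Suppose that the eigenvalues of $f$ satisfy $|\lambda_a|\le\kappa t$ and $|\lambda_a-\lambda_b|\ge t\ge1$. Then on the disc of radius $\frac12$ the eigenprojections satisfy
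\[
\Pi_a-\Pi_a^\dagger=\err,\qquad \nabla^u\Pi_a=\err,
\]
with constants depending only on $n$ and $\kappa$.
\end{thm}

On $S$ it follows that $\psi=O(t)$ and $\nabla\Pi_a=\err$. We regard the $\Pi_a$ as a single projection $\Pi$ on $\tilde S$. For a function or form $\eta$ on $\tilde S$, let $\hat\eta$ be the sum of $\eta\Pi$ over the sheets.

\begin{lem}\label{lem:gap}
If $s$ is a compactly supported traceless section of $\End E$ on $C-P$, then $\|s\|_{L^2(S)}=O(\|(\nabla^u-\psi)s\|_{L^2})$.
\end{lem}

\begin{proof}
Since $(\nabla^u)^*\psi=0$, integration by parts gives
\[
\|(\nabla^u-\psi)s\|^2=\|\nabla^us\|^2+\|[\psi,s]\|^2 .
\]
Let $f=\Tr(\Pi s)$. On $S$ the off-diagonal part $s-\hat f$ is $O(t^{-1}|[\psi,s]|)$. Also $|df|=O(|\nabla^us|)+\err|s|$, and $f$ has mean zero. Apply the Poincar\'e inequality on the connected surface $\tilde S$ and absorb the small term.
\end{proof}

\subsection{Almost holomorphic coordinates}

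\begin{prop}\label{prop:coords}
There are a lattice $\Lambda$ and a diffeomorphism
\[
\zeta=x+i\theta:h^{-1}(\cC)\to\cC\times\bT,\qquad \bT=i\R^{2d}/i\Lambda,
\]
with the following properties. Let $J_0$ be the standard complex structure.
\begin{enumerate}
\item $\sg$ is uniformly equivalent to the Euclidean metric.
\item $J=J_0+\err$ and $\Omega=c\,d\zeta_1\wedge\dots\wedge d\zeta_{2d}+\err$, with $c\neq0$.
\item If $y_i\to\infty$ and $y_i/|y_i|$ converges to an interior direction of $\cC$, then $\sg$ on $B_1(y_i)\times\bT$ converges uniformly to a constant metric.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\gamma_j$ as a sum of embedded loops, and thicken each to an annulus of parallel loops with a smooth compactly supported probability density. Averaged integration over $\gamma_j$ is then $\int_{\tilde S}\eta_j\wedge(\cdot)$, for a closed compactly supported real form $\eta_j$. The line bundle $\operatorname{im}\Pi$ has the connection $\Pi\nabla$. Let $-\theta_j\in\R/2\pi\Z$ be the averaged argument of its holonomy around $\gamma_j$. We claim that for a tangent vector $a$,
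\begin{equation}\label{eq:dzeta}
d\zeta_j(a)=\int_C\Tr(\hat\eta_j\wedge a)+\err\|a\| .
\end{equation}
For the real part, use $\dot\lambda=\Tr(\Pi\dot\varphi)$ and the fact that $\Pi$ is almost hermitian. For the imaginary part, the variation of $-\log\mathrm{Hol}$ along a loop is the integral of $\Tr(\Pi a)+\Tr(\Pi[\dot\Pi,\nabla\Pi])$, and $\dot\Pi=O(|a|/t)$. In (C) the loops also move with $t$. This contributes $dt(a)=O(\|a\|)$ times a flux of the curvature $\Tr(\Pi\,\nabla\Pi\wedge\nabla\Pi)=\err$. So \eqref{eq:dzeta} holds.

Next we construct a dual frame. The $L^2$ $1$-forms decompose orthogonally as $\cH\oplus\overline{\nabla C_c^\infty}\oplus\overline{\nabla^*C_c^\infty}$. Write $\hat\eta_k=a_k+a_k'+a_k''$ accordingly. For $SL_n$, $a_k$ is traceless because $\Tr\hat\eta_k$ is exact.

The form $\nabla\hat\eta_k$ is traceless, supported in $S$, and $\err$. On $2$-forms $\nabla^*=\pm*(\nabla^u-\psi)*$. So for any compactly supported $2$-form $w$, Lemma \ref{lem:gap} gives
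\[
\langle\hat\eta_k,\nabla^*w\rangle=\langle\nabla\hat\eta_k,w\rangle=\err\|\nabla^*w\| .
\]
Thus $\|a_k''\|=\err$. Under $\int\Tr(\cdot\wedge\cdot)$, the form $a'_k$ pairs to zero with every closed $L^2$ form. Hence, up to errors $\err$,
\begin{equation}\label{eq:pairing}
d\zeta_j(a_k)=\varpi(a_j,a_k)=\int_C\Tr(\hat\eta_j\wedge\hat\eta_k)=\int_{\tilde S}\eta_j\wedge\eta_k=\pm\gamma_j\cdot\gamma_k .
\end{equation}
The $a_k$ and the $d\zeta_j$ are bounded, and the main term of \eqref{eq:dzeta} is complex linear. So $\zeta$ is a local diffeomorphism satisfying (1) and (2). It is proper and $h^{-1}(\cC)$ is connected, so it is a connected finite covering of $\cC\times(\R/2\pi\Z)^{2d}$. This gives $\Lambda$.

For (3), take any sequence of points over $B_1(y_i)$. The rescaled spectral curves converge to some $\Sigma_\beta$. For $\eta$ in the complex span of the $\eta_k$, let $a_\eta$ be the harmonic part of $\hat\eta$, and $\|\eta\|_\beta$ the Hodge norm of the class of $\eta$ on $\Sigma_\beta$.

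Let $f$ be a smooth function on $\Sigma_\beta$ vanishing near the fibers over $P$ and over the branch points. By Theorem \ref{thm:moch},
\[
\|a_\eta\|\le\|\hat\eta+\nabla\hat f\|\to\|\eta+df\|_{L^2(\Sigma_\beta)} .
\]
Such $f$ are dense in $W^{1,2}(\Sigma_\beta)$, so $\limsup\|a_\eta\|\le\|\eta\|_\beta$. Now let $\eta'$ represent the Hodge star of the class of $\bar\eta$. By \eqref{eq:pairing},
\[
\|\eta\|_\beta^2=\lim|\varpi(a_\eta,a_{\eta'})|\le\|\eta\|_\beta\liminf\|a_\eta\| .
\]
Thus $\|a_\eta\|\to\|\eta\|_\beta$, which together with \eqref{eq:pairing} proves (3).
\end{proof}

\subsection{Growth of regular functions}

\begin{lem}\label{lem:growth}
Every regular function $f$ on $\cM$ satisfies $|f|\le e^{O(t)}$ on $h^{-1}(\cC)$.
\end{lem}

\begin{proof}
Parallel transport along a fixed path in $S$ has norm at most $e^{O(t)}$, since $\psi=O(t)$. This settles (A) and (B).

In (C), take rays $R_l$ at successive angles $\pi/(m+1)$, along which the $\re q_a$ are distinct. Let $\Phi_l=(s_1,\dots,s_n)$ be the canonical fundamental solution on the closed sector between $R_l$ and $R_{l+1}$. The Stokes matrices are the transition matrices between the $\Phi_l$. The harmonic metric is asymptotic at $\infty$ to the diagonal model of \cite{BB}. So along these rays the $s_a$ are asymptotically orthogonal, and after rescaling the formal solutions the limits of $|e^{q_a}s_a|$ are bounded above and below in terms of $\tau$ alone.

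Let $r$ be the radius in the rescaled coordinate, and $r_0$ a large constant. Apply Theorem \ref{thm:moch} on discs of radius proportional to $r$. The residues of $\varphi$ are imaginary, so for $r\ge r_0$ the eigenvalues of $\psi(\partial_r)$ are $\partial_r\re q_a+O(tr^{-2})$.

Let $I$ index the $k$ largest of the $\re q_a$ on one of the two rays, and put $s_I=\bigwedge_{a\in I}s_a$. Then
\[
\partial_r\log|s_I|\ge-\sum_{a\in I}\partial_r\re q_a-O(tr^{-2}).
\]
Integrating inward from $\infty$ gives $|s_I|\le e^{O(t)}$ at $r=r_0$. For $k=n$ the reverse inequality holds too. The two rays order the $\re q_a$ oppositely, so each $s_a$ is obtained by contracting one $s_I$ from each ray and dividing by $\det\Phi_l$. Hence $\Phi_l^{\pm1}$ at a base point, and so the Stokes matrices, are bounded by $e^{O(t)}$.
\end{proof}

\section{A corner of the character variety}\label{sec:corner}

In this section we fix a compactification $(X,D)$, and assume either that it is snc or that $\Omega$ has at most simple poles along $D$. Fix an embedding $X\subset\mathbb{CP}^N$, and let $\iota:\cM\to\mathbb{CP}^N$ be its restriction.

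\subsection{Shrinking fibers}

\begin{lem}\label{lem:shrink}
For almost every direction $\xi$ in $\cC$ the following holds. If $y_i\to\infty$ and $y_i/|y_i|\to\xi$, then the diameter of $\iota(\{y_i\}\times\bT)$ tends to $0$.
\end{lem}

\begin{proof}
Since $\cM$ is affine, $\iota^*\mathcal O(-1)$ is generated by global sections. Multiplying these by the homogeneous coordinates gives regular functions $f_k$ with no common zero. The function $u=\log\sum|f_k|^2$ is plurisubharmonic, and $dd^cu$ dominates the pulled-back Fubini--Study form. In particular $|d\iota|^2=O(\Delta_\sg u)$.

By Lemma \ref{lem:growth} and the Nullstellensatz, $|u|=O(t)$. Caccioppoli's inequality for the subharmonic function $u$ then shows that $\|du\|_{L^2}$ and $\int\Delta_\sg u$ are $O(t)$ on each $B_1(y)\times\bT$.

Let $\chi\ge0$ be a smooth function of integral $1$ supported in the unit ball. Put $\chi_y(x)=\chi(x-y)$ and $\bar u(y)=\int\chi_yu\,dx\,d\theta$. Let $d^c_0$ be the operator defined by $J_0$. For a unit vector $e\in\R^{2d}$,
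\[
\partial_e^2\bar u(y)=\int\chi_y\,dd_0^cu(e,J_0e)\,dx\,d\theta=\int\chi_y\,dd^cu(e,Je)\,dx\,d\theta+\err .
\]
The first equality holds because $\theta$-derivatives integrate to zero. For the second, replace $d_0^c$ by $d^c$ after one integration by parts, and then replace $J_0e$ by $Je$. By Proposition \ref{prop:coords}(2) and the bounds above, both errors are $\err$.

The last integrand is nonnegative, and its sum over a basis $e$ is comparable to $\chi_y\Delta_\sg u$. The Hessian of $\sqrt{1+|y|^2}$ is at least $(1+|y|^2)^{-3/2}$. So, after truncating $\cC$ further, $v=\bar u+\sqrt{1+|y|^2}$ is convex, $v=O(|y|)$, and
\begin{equation}\label{eq:energy}
\int\chi_y|d\iota|^2\,dx\,d\theta=O(\Delta v(y)).
\end{equation}

As $s\to\infty$ the convex functions $v(sy)/s$ converge to a convex homogeneous function $v_\infty$. Let $\xi$ be a point where $v_\infty$ is differentiable. By the convergence of gradients of convex functions, $dv\to dv_\infty(\xi)$ uniformly on $B_2(y_i)$. The divergence theorem gives $\int_{B_2(y_i)}\Delta v\to0$. By \eqref{eq:energy}, the energy of $\iota$ on $B_1(y_i)\times\bT$ tends to $0$.

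It remains to make this pointwise. By Proposition \ref{prop:coords}(3), the volume ratios of all balls below a fixed radius tend to $1$. Since $\sg$ is Ricci-flat, Anderson's theorem \cite[Theorem 3.2]{An} gives harmonic coordinates on balls of a fixed size, in which $\sg$ has uniform smooth bounds. The map $\iota$ is holomorphic between K\"ahler manifolds, hence harmonic. For a smooth harmonic map of small energy on such a ball, $|d\iota|^2$ at the center is bounded by a constant times the energy \cite[Theorem 2.2]{Sc}. So $|d\iota|\to0$ uniformly on $\{y_i\}\times\bT$.
\end{proof}

\subsection{The limit is a corner}

\begin{lem}\label{lem:exact}
If $q\in D$ is not a corner, then $\Omega$ is exact on $U\cap\cM^s$ for some neighborhood $U$ of $q$.
\end{lem}

\begin{proof}
In the snc case, $U-D$ retracts onto a torus of dimension less than $2d$.

In the other case, take a resolution $\nu:X'\to X$ which is an isomorphism over $\cM^s$, such that $D'=X'-\cM^s$ is snc and $F=\nu^{-1}(q)_{\rm red}$ is a divisor. The pair $(X,D)$ is log canonical, and $q$ is not a log canonical center. So $\nu^*\Omega$ is a top-degree section of the complex $\Omega^\bullet_{X'}(\log D')(-F)$.

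This complex is exact at every point of $F$: if $w$ defines a component of $F$, the Lie derivative along $w\partial_w$ is both invertible and null-homotopic. Since $\nu$ is proper, the hypercohomology of the complex on $\nu^{-1}(U)$ vanishes in the limit over $U$. So the class of $\Omega$ vanishes for small $U$.
\end{proof}

\begin{prop}\label{prop:corner}
There are a corner $p$ with $\int_{T_p}\Omega\neq0$, a truncated cone $\cC'\subset\cC$, and a matrix $Q\in GL_{2d}(\R)$, such that $h^{-1}(\cC')$ lies in a small coordinate polydisc at $p$, and on it
\begin{equation}\label{eq:linear}
L:=(-\log|w_1|,\dots,-\log|w_{2d}|)=Qx+o(|x|).
\end{equation}
\end{prop}

\begin{proof}
Take $\xi$ as in Lemma \ref{lem:shrink}. Let $\cC_k$ be nested truncated cones which shrink to the direction $\xi$ and recede to infinity. The intersection of the closures of the $h^{-1}(\cC_k)$ in $X$ is a nonempty connected subset of $D$.

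By Lemma \ref{lem:shrink}, every neighborhood of a point of this set contains entire Hitchin fibers. By Proposition \ref{prop:coords}(2), $\Omega$ has nonzero integral over them. By Lemma \ref{lem:exact} the set consists of corners, so it is a single corner $p$. Thus for large $k$, $h^{-1}(\cC_k)$ lies in a given polydisc at $p$. The punctured polydisc retracts onto $T_p$. Hence $\int_{T_p}\Omega\ne0$, and the induced map $\bT\to T_p$ has nonzero degree.

Each $L_j$ is a positive harmonic function on $h^{-1}(\cC_k)$. By the \L ojasiewicz inequality, $|w_j|^{-1}$ is bounded near $p$ by a power of the norm in an affine embedding of $\cM$. So $L_j=O(t)$ by Lemma \ref{lem:growth}.

On a Ricci-flat ball of radius $R$, a positive harmonic function $f$ has $|df|=O(f/R)$ at the center \cite{CY}. Over a smaller cone we can take $R$ proportional to $t$. So there $d\log w_j$ is bounded.

Now translate $-\log w$ along any sequence going to infinity in a still smaller cone, and subtract constants. A subsequence converges to a Lipschitz map $\C^{2d}\to\C^{2d}$. The limit is $J_0$-holomorphic by Proposition \ref{prop:coords}(2), hence affine.

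Its linear part $Q$ takes $i\Lambda$ to $2\pi i\Z^{2d}$ by minus the winding numbers of the $w_j$. So $Q$ is real, independent of the sequence, and invertible because $\bT\to T_p$ has nonzero degree. Thus the oscillation of $L-Qx$ on $B_1(y)\times\bT$ tends to $0$ as $y\to\infty$. Summing along segments gives \eqref{eq:linear}.
\end{proof}

\subsection{Comparing the two maps}

\begin{prop}\label{prop:collapse}
There is a map $c:\cD\to\bS$ with $c\circ\ev\simeq\bar h$ outside a compact set. On top homology, $c$ sends a cycle to $\pm$ its coefficient at $\sigma_p$.
\end{prop}

\begin{proof}
Choose closed round cones $\cC_2\subset\cC_1$, with $\cC_2-0$ in the interior of $\cC_1$, and with the directions of $\cC_1$ interior to those of $\cC'$. By \eqref{eq:linear}, $Q(\cC_1-0)$ lies in the open positive orthant. Let $\mathcal T\subset\cM$ be the closed set lying over a truncation of $\cC_1$. Let $\mathcal P$ be the subset of the punctured polydisc where $Q^{-1}L\in\cC_2$ and $|Q^{-1}L|>R$.

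By \eqref{eq:linear}, for large $R$ the set $\mathcal P$ meets $\mathcal T$ but misses its boundary. Since $\mathcal P$ is connected, $\mathcal P\subset\mathcal T$.

Let $\kappa:\R^{2d}-0\to\bS$ be a scale-invariant map which sends everything outside the interior of $\cC_2$ to a base point $*$, and the remaining directions homeomorphically to $\bS-*$. Then $\kappa\circ x^\infty$, extended by $*$, is a self-map $\kappa'$ of $\bS$. We choose the orientation so that it has degree $1$. Define $c=\kappa\circ Q^{-1}$ on $\sigma_p$, in barycentric coordinates, and $c=*$ elsewhere.

Use the map $\ev$ chosen in \S\ref{sec:cpt}. Suppose that a sequence tends to $D$ with $c\circ\ev\ne*$. Then all $2d$ functions $\phi_i$ belonging to $\sigma_p$ tend to $\infty$, so the sequence converges to $p$ and is eventually in $\mathcal P$.

Therefore, outside a compact set, $c\circ\ev$ and $\kappa'\circ\bar h$ both equal $*$ off $\mathcal T$. On $\mathcal T$ they are $\kappa(Q^{-1}L)$ and $\kappa(x^\infty)$, whose distance tends to $0$ by \eqref{eq:linear}. Uniformly close maps to a sphere are homotopic, and $\kappa'$ is homotopic to the identity.
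\end{proof}

\section{The skeleton}

\subsection{Skeletons of volume forms}
Let $\Omega$ be a rational top form on an irreducible variety $V$. Consider real valuations $v$ of $\C(V)$ which are monomial in local coordinates $w_j$ on some smooth model. Writing $\Omega=f\bigwedge d\log w_j$, set $\wt(v)=v(f)$.

We call $\Omega$ \emph{logarithmic} if $\wt\ge0$. It then has at most simple poles on every normal model. Its \emph{skeleton} is $\Sk(V)=\{\wt=0\}$, a birational invariant of $(V,\Omega)$. The \emph{link} is the quotient of $\Sk(V)-0$ by $\R_+$. We use the following standard properties \cite{JM,BM,MMS}.
\begin{itemize}
\item[(S1)] The invariant form on a torus is logarithmic. Its skeleton is the real vector space of monomial valuations. More generally, the skeleton of $(\C^\times)^k\times V$ is $\R^k\times\Sk(V)$, consisting of Gauss extensions.
\item[(S2)] If $V'\dashrightarrow V$ is Galois with finite group $W$, then $\Omega$ is logarithmic if and only if its pullback is, and $\Sk(V)=\Sk(V')/W$.
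\item[(S3)] If $(X,D)$ is projective and dlt, and $\operatorname{div}\Omega=-D$, then the link is homeomorphic to $\cD$.
\end{itemize}

\begin{prop}\label{prop:skeleton}
In each of the cases (A), (B), (C):
\begin{enumerate}
\item $\Omega$ is logarithmic, and the link of $\Sk(\cM)$ is homeomorphic to $S^{2d-1}$.
\item A regular function $f$ with $v(f)\ge0$ for all $v\in\Sk(\cM)$ is constant.
\end{enumerate}
\end{prop}

\subsection{Punctured curves}

\begin{proof}[Proof of Proposition \ref{prop:skeleton} in cases (B) and (C)]
First we show that $\cM$ contains an open algebraic torus. In (B) this is the top-dimensional cell of Su's decomposition \cite{Su1}.

In (C) we use the open cell of the decomposition in \cite{Me}, which is as follows. Solving for the first and last Stokes matrices leaves the condition $S_2\cdots S_{2m+1}\in U_-\tau U_+$. Let $B_i(z)$ be the block $\left(\begin{smallmatrix}z&-1\\1&0\end{smallmatrix}\right)$ in rows and columns $i,i+1$. Using reduced words for the longest permutation, we can write $S_2\cdots S_{2m+1}=\pm B_{i_1}(z_1)\cdots B_{i_l}(z_l)$, with $l=mn(n-1)$ free parameters $z_k$.

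Require all partial products to have a Gauss decomposition. At step $k$ this is the condition $z_k'\neq0$, where $z_k'$ is $z_k$ plus a function of the earlier variables. The diagonal factor is then multiplied by the simple coroot $\alpha_{i_k}^\vee(z'_k)$. Every simple coroot occurs, so fixing $\tau$ cuts out a coset of a subtorus. Its quotient by the free action of $H$ is a torus, open in $\cM$.

On this open torus, $\Omega$ is an invariant form times a character. If the character were nontrivial, $\Omega$ would be exact there. But Proposition \ref{prop:corner}, for an snc compactification, gives a corner with $\int_{T_p}\Omega\neq0$. We can move $T_p$ off any hypersurface, by taking radii $e^{-sy_j}$ with the $y_j>0$ rationally independent and $s$ large, since one monomial of the local equation then dominates. So the character is trivial. Both claims now follow from (S1).
\end{proof}

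\subsection{Cutting a compact curve}
In case (A), let $\cM_S$ be the $SL_n$ variety. Put $\Gamma=H^1(C,\mu_n)$ and $\cM_P=\cM_S/\Gamma$, a component of the $PGL_n$ character variety.

Let $\gamma\subset C$ be the nonseparating loop with holonomy $A_1$. Ordering the eigenlines of $A_1$ gives a cover $\tilde\cM_P$ of an open subset of $\cM_P$, with group $W=S_n$. This cover is irreducible. Indeed, $\cM_S$ is normal, and we get the full monodromy group by taking $B_1=1$ and letting $A_1$ vary freely.

The surface $C-\gamma$ has two punctures $o,o'$. We use the coordinates of Fock and Goncharov \cite{FG} on $PGL_n$ local systems over it with an invariant flag at each puncture. For each ideal triangulation, the generic configurations form a torus. Its coordinates $X_j$ are indexed by the lattice points $(i,b,c)$, $i+b+c=n$, of the triangles, other than their vertices. They have the following properties.
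\begin{itemize}
\item They are scale-invariant Laurent monomials (triple and double ratios) in the determinants $\Delta_{ibc}=F_1^i\wedge F_2^b\wedge F_3^c$ of the three flags of a triangle.
\item Let $a_k$ and $a'_k$ be the eigenvalues at $o$ and $o'$. Up to sign and inversion, $a_k/a_{k+1}$ is the product of the coordinates whose index at $o$ is $k$, and likewise for $o'$.
\item The Goldman bracket is $\{X_j,X_k\}=\varepsilon_{jk}X_jX_k$; see also \cite{Sun}.\item Changes of triangulation are compositions of mutations.
\end{itemize}

Lift the local systems to $GL_n$. The eigenvalues $(a,a')$, modulo $(sa,s^{-1}a')$, give a dominant morphism from the coordinate torus to the torus $\{\prod a_ka_k'=1\}/\C^\times$. Any such morphism is monomial and surjective. So the equations $a_ka_k'=\omega$ cut out a nonempty union $Y$ of cosets of a subtorus.

The ways of gluing a point of $Y$ back along $\gamma$ form a torsor for the diagonal torus $H$. Since $\tilde\cM_P$ is irreducible, $Y$ is a single coset, and $\tilde\cM_P$ is birational to $H\times Y$.

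By Goldman \cite{Go}, the action of $H$ is Hamiltonian, with moment map $\log a$, and its reductions are the symplectic leaves in $Y$. These are cosets with invariant symplectic forms. Hence
\begin{equation}\label{eq:chart}
\Omega\text{ pulls back to an invariant form on }H\times Y .
\end{equation}
So $\Omega$ is logarithmic, and
\[
\Sk(\cM_P)=(\fh\times\Sk(Y))/W,\qquad \fh=\Sk(H)\simeq\R^{n-1}.
\]
The eigenvalues $a$ give a $W$-equivariant linear surjection $\ell:\Sk(Y)\to\fh$.

\subsection{Reflections}
The next computation is a form of the formula of Goncharov and Shen \cite{GS} for the Weyl group action at a puncture.

\begin{lem}\label{lem:wall}
If the simple reflection $s_i$ fixes $\ell(v)$, then it fixes $v\in\Sk(Y)$.
\end{lem}

\begin{proof}
The reflection $s_i$ changes the flag at $o$ and then the flag at $o'$. Each step is Poisson, so it takes the skeleton of a coset like $Y$ to the skeleton of another.

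On such cosets, a change of triangulation acts on the numbers $v(X_j)$ by a map which does not depend on the coset. For a factor $1+X_j^{\pm1}$ appears in a mutation only if some $\varepsilon_{jk}\ne0$. Then $X_j$ is nonconstant on the symplectic leaves, so $v(1+X_j^{\pm1})=\min(0,\pm v(X_j))$. Thus it suffices to show that the step at $o$ preserves all $v(X_j)$ for one triangulation; the step at $o'$ is symmetric.

Triangulate using $o'$ alone, put $o$ inside a triangle, and join it to the three corners. Let $e_k$ be eigenvectors at $o$. We must replace $F^i=F^{i-1}\wedge e_i$ by $F^{i-1}\wedge e_{i+1}$.

List the determinants $\Delta_{ibc}$ around a lift of $o$ in order, indexed by $j\in\Z$, and let $z_j$ be the factor by which the $j$-th one changes. Each coordinate is multiplied by a Laurent monomial of degree zero in the $z_j$. So we must show that $v(z_j/z_k)=0$.

Put $\delta_j=z_{j+1}-z_j$. The three-term Pl\"ucker relation gives
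\[
\delta_j=\pm\frac{\Delta_{i+1,b,c-1}\,\Delta_{i-1,b+1,c}}{\Delta_{i,b,c}\,\Delta_{i,b+1,c-1}} .
\]
Hence $\delta_j/\delta_{j-1}$ is, up to sign and inversion, the coordinate at the $j$-th point. One circuit has $r=3(n-i)$ points, and $z_{j+r}=\mu z_j$ with $\mu=(a_i/a_{i+1})^{\pm1}$. Therefore
\begin{equation}\label{eq:sum}
(\mu-1)z_j=\delta_j+\dots+\delta_{j+r-1},\qquad \delta_{j+r}=\mu\delta_j .
\end{equation}

No two terms of this sum have constant ratio on $Y$. Indeed, if a monomial is constant on $Y$, then a power of it is a monomial in the ratios of eigenvalues, so it has the same exponents in the three triangles at $o$. This fails for a product over a proper nonempty arc of the circuit.

So the monomial valuation $v$ of $(\mu-1)z_j/\delta_0$ is the minimum of $v(\delta_k/\delta_0)$ over $r$ consecutive values of $k$. By assumption $v(\mu)=0$, so this minimum is independent of $j$.
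\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:skeleton} in case (A)]
Let $\fh^+$ be a closed Weyl chamber, and split $\ell^{-1}(\fh^+)=\fh^+\times\ker\ell$ linearly. By Lemma \ref{lem:wall}, $v$ and $\ell(v)$ have the same stabilizer. So the splitting extends to a $W$-equivariant homeomorphism $\Sk(Y)\simeq\fh\times\ker\ell$, with $W$ acting trivially on $\ker\ell$.

The action of $W$ on $\fh\times\Sk(Y)$ is affine on the fibers $\fh$, with the standard linear part. Averaging the zero section over $W$ gives an equivariant section, and subtracting it makes the action linear. Altogether we get homeomorphisms
\begin{equation}\label{eq:skP}
\Sk(\cM_P)\simeq(\fh\otimes\C)/W\times\ker\ell\simeq\C^{n-1}\times\ker\ell .
\end{equation}
They commute with $\R_+$, which acts on the right linearly with positive weights. So the link is a sphere.

Next we pass to $SL_n$ and $GL_n$; here $\Omega$ is logarithmic by (S2). The group $\Gamma$ is generated by central twists along nonseparating loops. The central twist along $\gamma$ lies in the torus of twists acting on the corresponding cover of $\cM_S$. By (S1) it fixes the skeleton of that cover pointwise, and by (S2) it fixes $\Sk(\cM_S)$. So $\Sk(\cM_S)=\Sk(\cM_P)$. The $GL_n$ variety is $(\cM_S\times(\C^\times)^{2g})/\Gamma$, so its skeleton is $\Sk(\cM_P)\times\R^{2g}$. This proves (1).

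For (2), observe that the pullback of $f$ to the cover is a Laurent polynomial in the twist variables. The skeleton contains Gauss extensions with arbitrary real weights on these variables. So $v(f)\ge0$ forces $f$ to be invariant under twisting along $\gamma$, and likewise along every nonseparating loop. For $GL_n$ the same argument applies to $(\C^\times)^{2g}$.

Thus $f$ descends to $\cM_P$. It is invariant under all nonseparating Dehn twists, hence under the mapping class group. This group acts ergodically on the $PU(n)$ locus of $\cM_P$ \cite{PX}, which is Zariski dense. So $f$ is constant.
\end{proof}

\section{Hitchin fibrations and dual complexes}

We can now put the two sides together.

\begin{thm}\label{thm:main}
Let $n\ge3$, and let $\cM$ be any of the spaces (A), (B), (C).
\begin{enumerate}
\item $\cM$ has a compactification with $K_X+D\sim0$ whose dual complex is homeomorphic to $S^{2d-1}$.
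\item For every compactification there is a homotopy equivalence $\sigma:\bS\to\cD$ such that $\sigma\circ\bar h$ and $\ev$ are homotopic outside a compact subset of $\cM$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Let $X_0$ be the normalized projective closure of $\cM$, and $(X_1,D_1)\to X_0$ a $\mathbb Q$-factorial dlt modification with respect to the reduced boundary. It is an isomorphism over $\cM$, which is terminal and locally factorial.

Since $\Omega$ is logarithmic, $Z=\operatorname{div}\Omega+D_1$ is effective and supported on $D_1$. The weight $\wt(v)$ is the sum of $v(Z)$ and the log discrepancy of $(X_1,D_1)$ at $v$, so $v(Z)=0$ on the skeleton. By Proposition \ref{prop:skeleton}(2), $H^0(X_1,kZ)=\C$ for all $k\ge0$.

Let $F$ be the pullback of the hyperplane at infinity, and $F'$ that of a general hyperplane. For small rational $\delta>0$, the divisor $D_1-\delta F+\delta F'\sim_{\mathbb Q}D_1$ is a big klt boundary. By \cite{BCHM}, a $(K_{X_1}+D_1)$-minimal model program with scaling ends with a dlt pair $(X,D)$ on which the transform of $Z$ is semiample. That transform must then be zero, so $\operatorname{div}\Omega=-D$.

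Every curve contracted along the way is negative on the transform of $Z$, so it lies in the boundary. Hence $\cM$ is open in $X$. Since $\cM$ is affine, its complement has pure codimension one, and so equals $D$. Now apply (S3) and Proposition \ref{prop:skeleton}(1).

(2) Let $(X,D)$ now be any compactification. Since $\Omega$ is logarithmic, \S\ref{sec:corner} applies. By (1) and \S\ref{sec:cpt}, $\cD$ is a homotopy sphere of dimension $2d-1$. It suffices to show that the map $c$ of Proposition \ref{prop:collapse} has degree $\pm1$, for we can then take $\sigma$ to be a homotopy inverse.

Let $r_q$ be the iterated residue of $\Omega$ at a corner $q$. By the residue theorem on the one-dimensional strata, $\sum r_q\sigma_q$ is a cycle in $\cD$. For the compactification of (1) the dual complex is a connected manifold, so there all the residues are $\pm r$ for a single $r\neq0$.

In general, suppose that $r_q\neq0$. A monomial valuation at $q$ with rationally independent weights then lies in the skeleton. So it is also monomial at a corner of the compactification of (1). The two systems of coordinates give two bases of the same value group, and hence $r_q=\pm r$.

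Thus $r^{-1}\sum r_q\sigma_q$ is an integral cycle with coefficients $0,\pm1$. Its coefficient at $\sigma_p$ is nonzero by Proposition \ref{prop:corner}. So $c$ has degree $\pm1$.
\end{proof}

\section{The case of $SL_3$ in genus $2$}\label{sec:example}

We end with the smallest space in family (A), for which $d=8$. The Hitchin base is
\[
H^0(K_C^2)\oplus H^0(K_C^3)=\C^3\oplus\C^5,
\]
so $\bS=S^{15}$. The curve $\Sigma$ has genus $10$, and the Hitchin fibers near it are real tori of dimension $16$.

On the other side, $C-\gamma$ is a twice-punctured torus. An ideal triangulation has $6$ edges and $4$ triangles, giving $16$ coordinates. Matching the eigenvalues leaves $\dim Y=14$, and the twists add $2$ more. So \eqref{eq:skP} reads
\[
\Sk(\cM)\simeq\C^2/S_3\times\R^{12}\simeq\R^{16}.
\]
By Proposition \ref{prop:corner}, an open cone of Hitchin fibers runs into a point where $16$ boundary divisors meet. There the $16$ real periods of $\lambda$ are, to leading order, independent linear combinations of the logarithms of the distances to these divisors. By Proposition \ref{prop:collapse}, this one cone already determines the homotopy class of $\bar h$.

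\begin{thebibliography}{99}\small
\bibitem{An} M. Anderson, Convergence and rigidity of manifolds under Ricci curvature bounds, \emph{Invent. Math.} 102 (1990).
\bibitem{BNR} A. Beauville, M. S. Narasimhan, S. Ramanan, Spectral curves and the generalised theta divisor, \emph{J. reine angew. Math.} 398 (1989).
\bibitem{BS} G. Bellamy, T. Schedler, Symplectic resolutions of character varieties, \emph{Geom. Topol.} 27 (2023).
\bibitem{BB} O. Biquard, P. Boalch, Wild non-abelian Hodge theory on curves, \emph{Compos. Math.} 140 (2004).
\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, Existence of minimal models for varieties of log general type, \emph{J. Amer. Math. Soc.} 23 (2010).
\bibitem{BM} M. Brown, E. Mazzon, The essential skeleton of a product of degenerations, \emph{Compos. Math.} 155 (2019).
\bibitem{CY} S.-Y. Cheng, S.-T. Yau, Differential equations on Riemannian manifolds and their geometric applications, \emph{Comm. Pure Appl. Math.} 28 (1975).
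\bibitem{dCHM} M. de Cataldo, T. Hausel, L. Migliorini, Topology of Hitchin systems and Hodge theory of character varieties: the case $A_1$, \emph{Ann. of Math.} 175 (2012).
\bibitem{dFKX} T. de Fernex, J. Koll\'ar, C. Xu, The dual complex of singularities, \emph{Adv. Stud. Pure Math.} 74 (2017).
\bibitem{FG} V. Fock, A. Goncharov, Moduli spaces of local systems and higher Teichm\"uller theory, \emph{Publ. Math. IH\'ES} 103 (2006).
\bibitem{Fr} L. Fredrickson, Exponential decay for the asymptotic geometry of the Hitchin metric, \emph{Comm. Math. Phys.} 375 (2020).
\bibitem{FN} L. Fredrickson, A. Neitzke, From $S^1$-fixed points to $\mathcal W$-algebra representations, arXiv:1709.06142.
\bibitem{GMN} D. Gaiotto, G. Moore, A. Neitzke, Wall-crossing, Hitchin systems, and the WKB approximation, \emph{Adv. Math.} 234 (2013).
\bibitem{Go} W. Goldman, Invariant functions on Lie groups and Hamiltonian flows of surface group representations, \emph{Invent. Math.} 85 (1986).
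\bibitem{GS} A. Goncharov, L. Shen, Donaldson--Thomas transformations of moduli spaces of $G$-local systems, \emph{Adv. Math.} 327 (2018).
\bibitem{HMMS} T. Hausel, A. Mellit, A. Minets, O. Schiffmann, $P=W$ via $\mathcal H_2$, arXiv:2209.05429.
\bibitem{Hi} N. Hitchin, The self-duality equations on a Riemann surface, \emph{Proc. London Math. Soc.} 55 (1987).
\bibitem{HS} P. Huang, T. Su, The geometric $P=W$ conjecture for rank two character varieties, arXiv:2612.03158.
\bibitem{JM} M. Jonsson, M. Musta\c t\u a, Valuations and asymptotic invariants for sequences of ideals, \emph{Ann. Inst. Fourier} 62 (2012).
\bibitem{KNPS} L. Katzarkov, A. Noll, P. Pandit, C. Simpson, Harmonic maps to buildings and singular perturbation theory, \emph{Comm. Math. Phys.} 336 (2015).
\bibitem{KS} M. Kontsevich, Y. Soibelman, Affine structures and non-Archimedean analytic spaces, \emph{Progr. Math.} 244 (2006).
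\bibitem{Li} Y. Li, Strominger--Yau--Zaslow conjecture for Calabi--Yau hypersurfaces in the Fermat family, \emph{Acta Math.} 229 (2022).
\bibitem{MS} D. Maulik, J. Shen, The $P=W$ conjecture for $GL_n$, \emph{Ann. of Math.} 200 (2024).
\bibitem{MMS} M. Mauri, E. Mazzon, M. Stevenson, On the geometric $P=W$ conjecture, \emph{Selecta Math.} 28 (2022).
\bibitem{Me} A. Mellit, Cell decompositions of character varieties, arXiv:1905.10685.
\bibitem{Mo1} T. Mochizuki, Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces, \emph{J. Topol.} 9 (2016).
\bibitem{Mo2} T. Mochizuki, Asymptotic behaviour of the Hitchin metric on the moduli space of Higgs bundles, preprint (2023).
\bibitem{NS} A. N\'emethi, S. Szab\'o, The geometric $P=W$ conjecture in the Painlev\'e cases via plumbing calculus, \emph{Int. Math. Res. Not.} (2022).
\bibitem{PX} D. Pickrell, E. Xia, Ergodicity of mapping class group actions on representation varieties, I, \emph{Comment. Math. Helv.} 77 (2002).
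\bibitem{Sc} R. Schoen, Analytic aspects of the harmonic map problem, \emph{MSRI Publ.} 2 (1984).
\bibitem{Si1} C. Simpson, Harmonic bundles on noncompact curves, \emph{J. Amer. Math. Soc.} 3 (1990).
\bibitem{Si2} C. Simpson, Moduli of representations of the fundamental group of a smooth projective variety II, \emph{Publ. Math. IH\'ES} 80 (1994).
\bibitem{Si3} C. Simpson, The dual boundary complex of the $SL_2$ character variety of a punctured sphere, \emph{Ann. Fac. Sci. Toulouse} 25 (2016).
\bibitem{Su1} T. Su, Cell decomposition and dual boundary complexes of character varieties, preprint (2023).
\bibitem{Su2} T. Su, Dual boundary complexes of Betti moduli spaces over the two-sphere with one irregular singularity, preprint.
\bibitem{Su3} T. Su, Log Calabi--Yau compactifications of relative character varieties, preprint.
\bibitem{Sun} Z. Sun, Rank $n$ swapping algebra for $PGL_n$ Fock--Goncharov $\mathcal X$ moduli space, \emph{Math. Ann.} 380 (2021).
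\bibitem{Yo} K. Yokogawa, Compactification of moduli of parabolic sheaves and moduli of parabolic Higgs sheaves, \emph{J. Math. Kyoto Univ.} 33 (1993).
\end{thebibliography}
\end{document}
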